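\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Infinitely many anomalous extinction rates\\ for the fast diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n\ge3$ and $0<m<\frac{n-2}{n+2}$. The equation $u_t=\Delta u^m$ is known to have radially symmetric fast decaying solutions $(T-t)^\alpha f((T-t)^\beta x)$ for exactly one value of $\beta$, the anomalous exponent. We prove that without radial symmetry this exponent is not unique. If $n\ge5$, then every $m$ in an interval $(m_0,\frac{n-2}{n+2})$ has infinitely many anomalous exponents. If $n=3,4$, their number tends to infinity as $m\nearrow\frac{n-2}{n+2}$. Each of these self-similar solutions describes the extinction of a solution with smooth compactly supported initial value, in $\R^n$ and in any smooth bounded domain. For $n\ge5$ such initial values therefore produce infinitely many extinction rates. For all $m<\frac{n-3}{n+1}$ we obtain further rates from solutions which concentrate on spheres. We also prove that a profile which is even in each variable is either radially symmetric or linearly unstable.
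\end{abstract}

\section{Introduction}

The fast diffusion equation
\begin{equation}\label{fde}
u_t=\Delta u^m,\qquad 0<m<1,
\end{equation}
is a model for diffusion in plasmas and in semiconductors. For $m=\frac{n-2}{n+2}$ it is the Yamabe flow of a conformally flat metric. General accounts are given in the books \cite{DK}, \cite{V} and the survey \cite{BF}. Let $n\ge3$ and let $\Omega$ be $\R^n$ or a smooth bounded domain. We study the problem
\begin{equation}\label{problem}
\left\{\begin{aligned}
u_t&=\Delta u^m&&\mbox{in }\Omega\times(0,\infty)\\
u&=0&&\mbox{on }\partial\Omega\times(0,\infty)\\
u(\cdot,0)&=u_0\ge0&&\mbox{in }\Omega.
\end{aligned}\right.
\end{equation}
If $m<\frac{n-2}{n}$ and $u_0$ is bounded with compact support, then $u$ vanishes identically after a finite time $T$. The basic problem is to find the rate and the shape with which it vanishes. The natural candidates are the self-similar solutions $(T-t)^\alpha f((T-t)^\beta x)$, where
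\begin{equation}\label{elliptic}
\Delta f^m+\alpha f+\beta y\cdot\nabla f=0,\quad f>0,\qquad \alpha=\frac{2\beta+1}{1-m}.
\end{equation}

For initial values with the slow decay $|x|^{-2/(1-m)}$ the problem was studied by P.~Daskalopoulos, J.~King and N.~Sesum \cite{DS}, \cite{DKS}, A.~Blanchet, M.~Bonforte, J.~Dolbeault, G.~Grillo and J.L.~V\'azquez \cite{BBDGV}, M.~Fila, J.L.~V\'azquez and M.~Winkler \cite{FVW}, and K.M.~Hui and S.~Kim \cite{Hu}, \cite{HK}. These solutions have infinite mass. Many rates occur among them, but each rate is imposed by the tail of $u_0$.

When $u_0$ has compact support there is no tail, and the equation has to select $\beta$ by itself. Write $\la y\ra=(1+|y|^2)^{1/2}$. For $d\ge3$ we call a smooth solution $f$ of \eqref{elliptic} in $\R^d$ a \emph{profile in $\R^d$ with exponent $\beta$} if
\begin{equation}\label{fast}
C^{-1}\la y\ra^{2-d}\le f(y)^m\le C\la y\ra^{2-d}\quad\forall y\in\R^d
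\end{equation}
for some $C>0$. Following the formal analysis of J.R.~King \cite{K}, M.A.~Peletier and H.~Zhang \cite{PZ} proved that for $0<m<\frac{d-2}{d}$ there is exactly one number $\beta=\beta_*(d)$ for which a radially symmetric profile in $\R^d$ exists. It is called the anomalous exponent, and we write $\alpha_*(d)$ for the corresponding $\alpha$. V.A.~Galaktionov and L.A.~Peletier \cite{GP} showed that this profile governs the extinction of radially symmetric solutions with fast decay. M.~del Pino and M.~S\'aez \cite{PS} removed the symmetry assumption when $m=\frac{n-2}{n+2}$.

These results suggest that finite mass solutions have one universal extinction rate (see Chapter 7 of \cite{V}). On bounded domains the case $m=\frac{n-2}{n+2}$ is treated in \cite{GK}, \cite{SWZ}, \cite{JX}. For $m<\frac{n-2}{n+2}$ little is known about the rate beyond the bounds in \cite{BF}.

In this paper we show that just below $m=\frac{n-2}{n+2}$ there are many anomalous exponents, and that all of them are attained. Let
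\[
W(y)=c_n\la y\ra^{2-n},\quad c_n=(n(n-2))^{\frac{n-2}{4}},\quad
A=\frac{(n-2)\Gamma(n/2)^2}{4\Gamma(n)},\quad
S_k=\sum_{j=1}^{k-1}\Big(2\sin\frac{\pi j}{k}\Big)^{2-n},
\]
and let $e_{k,j}=(\cos\frac{2\pi j}{k},\sin\frac{2\pi j}{k},0,\dots,0)$. Our main result is the following.

\begin{thm}\label{existence-thm}
Let $K=\infty$ if $n\ge5$, and let $K\ge2$ be any integer if $n=3,4$. There exists $m_0<\frac{n-2}{n+2}$, depending only on $n$ and $K$, with the following property. For any $m_0<m<\frac{n-2}{n+2}$ and any integer $2\le k\le K$ there is a profile $f_k$ in $\R^n$ which is not radially symmetric about any point and whose exponent satisfies $\beta_*(n)<\beta_k<0$. Moreover, with $\eps=\frac1m-\frac{n+2}{n-2}$,
\begin{equation}\label{shape}
f_k(y)^m=(1+o(1))(1-m)^{\frac{m}{1-m}}\sum_{j=0}^{k-1}W(y-R_ke_{k,j}),
\end{equation}
\begin{equation}\label{exponents}
R_k^{n-2}=(1+o(1))\frac{S_k}{A\eps},\qquad
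\beta_k=-(1+o(1))\frac{(n+1)(n-2)}{4n}\,\frac{\eps}{R_k^2},
\end{equation}
where $o(1)\to0$ as $\eps\to0$, uniformly in $k$ and $y$.
\end{thm}

For $n\ge5$ the interval of values of $m$ does not depend on $k$, and $|\beta_k|$ is comparable to $k^{-2}\eps^{n/(n-2)}$. Thus a single equation has infinitely many anomalous exponents.

The second theorem holds in the whole range $m<\frac{n-2}{n+2}$ and for every profile. No symmetry, stability or nondegeneracy of the profile is assumed. We consider two situations.
\begin{enumerate}[(I)]
\item $d=n$, $\Sigma=\{x_0\}\subset\Omega$, and $\pi(x)=x-x_0$.
\item $3\le d<n$, $x=(x',x'')\in\R^{n-d+1}\times\R^{d-1}$, the set $\Omega$ is invariant under rotations of $x'$ and contains the sphere $\Sigma=\{|x'|=r_0,\ x''=0\}$ with $r_0>0$, and $\pi(x)=(|x'|-r_0,x'')\in\R^d$.
\end{enumerate}
In both cases $\varrho=|\pi(x)|$ is the distance from $x$ to $\Sigma$. Let $G$ be the Green potential in $\Omega$ of the uniform measure on $\Sigma$, normalized so that $\varrho^{d-2}G$ extends continuously by the value $1$ on $\Sigma$. In case (I) with $\Omega=\R^n$ we have $\varrho^{d-2}G\equiv1$.

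\begin{thm}\label{realization-thm}
Assume {\rm(I)} or {\rm(II)}. Let $0<m<\frac{d-2}{d+2}$ and let $f$ be a profile in $\R^d$ with exponent $\beta$. Then there exist $\kappa>0$ and $0\le u_0\in C_c^\infty(\Omega)$ such that the solution $u$ of \eqref{problem} and its extinction time $T$ satisfy
\begin{equation}\label{relative}
u(x,t)=\big(1+O((T-t)^\kappa)\big)\,(T-t)^\alpha f\big((T-t)^\beta\pi(x)\big)\,\big(\varrho^{d-2}G(x)\big)^{1/m}
\end{equation}
uniformly in $\Omega$ as $t\nearrow T$. In particular, for any $1\le q\le\infty$,
\begin{equation}\label{norms}
\lim_{t\nearrow T}(T-t)^{-\alpha+d\beta/q}\|u(\cdot,t)\|_{L^q(\Omega)}\quad\mbox{exists in }(0,\infty).
\end{equation}
\end{thm}

\begin{cor}\label{rates-cor}
Let $n\ge5$, $m_0<m<\frac{n-2}{n+2}$, and $\alpha_k=\frac{2\beta_k+1}{1-m}$. Then $\alpha_*(n)<\alpha_k<\frac1{1-m}$ and $\alpha_k\to\frac{1}{1-m}$ as $k\to\infty$. If $\Omega$ is $\R^n$ or any smooth bounded domain, then for every $k\ge2$ there exists $0\le u_0\in C_c^\infty(\Omega)$ such that
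\[
\lim_{t\nearrow T}(T-t)^{-\alpha_k}\|u(\cdot,t)\|_{L^\infty(\Omega)}=\max f_k .
\]
For $n=3,4$ the number of distinct rates obtained in this way tends to infinity as $m\nearrow\frac{n-2}{n+2}$.
\end{cor}

On a bounded domain one always has $\|u(\cdot,t)\|_{L^\infty}\ge c(T-t)^{1/(1-m)}$ \cite{BF}. For $n\ge5$ and $m$ as in the corollary, the exponent in this bound cannot be lowered. This is true even in a ball, where there is no solution with separated variables.

\begin{cor}\label{sphere-cor}
Let $n\ge4$, $0<m<\frac{n-3}{n+1}$, and let $\Omega$ be $\R^n$ or a ball. For every integer $d\le n$ with $d>\frac{2(1+m)}{1-m}$ there exists $0\le u_0\in C_c^\infty(\Omega)$ such that, as $t\nearrow T$, the maximum and the mass of $u(\cdot,t)$ are comparable to
\[
(T-t)^{\alpha_*(d)}\quad\mbox{and}\quad(T-t)^{\alpha_*(d)-d\beta_*(d)}
\]
respectively. Different values of $d$ give different pairs of exponents.
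\end{cor}

Our last result explains what distinguishes the radially symmetric profile. If \eqref{fde} is written in self-similar variables and linearized at a profile $f$, a perturbation $\psi$ of $f^m$ evolves by $\psi_s=\cA\psi$, where $s=-\log(T-t)$ and
\begin{equation}\label{A-defn}
\cA\psi=a^{-1}\big(\Delta\psi+\alpha a\psi+\beta y\cdot\nabla(a\psi)\big),\qquad a=m^{-1}f^{1-m}.
\end{equation}
We consider $\cA$ in $L^2(a\,dy)$. Time translation gives the eigenvalue $1$, with an eigenfunction that has the symmetries of $f$. Space translations give the eigenvalue $-\beta$. Dilations and rotations give the eigenvalue $0$.

\begin{thm}\label{symmetry-thm}
Let $n\ge3$, $0<m<\frac{n-2}{n+2}$, and let $f$ be a profile in $\R^n$ which is even in each variable.
\begin{enumerate}[\rm(i)]
\item If $y_i\partial_if\le0$ in $\R^n$ for all $i$, then $f$ is radially symmetric.
\item If $f$ is not radially symmetric, then $\cA$ has a real eigenvalue larger than $-\beta>0$ with an eigenfunction which is odd in one of the variables. This instability is not caused by a symmetry of \eqref{fde}.
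\end{enumerate}
\end{thm}

Part (ii) applies to $f_k$ for even $k$. The initial values in Theorem \ref{realization-thm} are found by adjusting finitely many parameters, and we make no claim about generic initial values. We also leave open whether non-radial profiles exist for every $m<\frac{n-2}{n+2}$.

The mechanism behind Theorem \ref{existence-thm} is as follows. For small $\eps>0$ an isolated bubble $W$ concentrates at a rate of order $\eps$ in the time $s$. Neighbouring bubbles oppose this, and at one particular spacing the two effects cancel. Only the much weaker attraction between the centres remains. It makes the whole polygon shrink, at the new rate $|\beta_k|$.

The balance between a slightly supercritical exponent and the interaction of positive bubbles goes back to M.~del Pino, P.~Felmer and M.~Musso \cite{PFM}. Polygons with many bubbles and weighted supremum norms are taken from J.~Wei and S.~Yan \cite{WY}. The use of local Pohozaev identities to compute Lagrange multipliers is taken from S.~Peng, C.~Wang and S.~Yan \cite{PWY}. The closest construction for \eqref{fde} is that of H.~Chen, S.~Kim and M.~Musso \cite{CKM}. They obtain ancient Yamabe flows, which are not self-similar, from polygons of bubbles at $m=\frac{n-2}{n+2}$.

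In Theorem \ref{realization-thm} we choose the unstable modes by a topological argument, an idea familiar from \cite{BK} and \cite{MZ}. Placing a lower dimensional singularity on a sphere follows P.~Rapha\"el \cite{R}. Theorem \ref{symmetry-thm} is in the spirit of the work of T.H.~Colding and W.P.~Minicozzi \cite{CM} on mean curvature flow.

The paper is organized as follows. Theorem \ref{existence-thm} is proved in section two. In section three we study $\cA$ and prove Theorem \ref{symmetry-thm}. In section four we construct approximate solutions and barriers. Theorem \ref{realization-thm} and its corollaries are proved in section five.

Throughout the paper we let
\[
p=\frac1m,\qquad\theta=\frac{2}{p-1},\qquad\Lambda v=y\cdot\nabla v+\theta v,
\]
and $\cN g=(-\Delta)^{-1}g$ denotes the Newtonian potential of $g$. Whenever a profile in $\R^d$ is considered we assume $m<\frac{d-2}{d+2}$, that is $(p-1)(d-2)>4$, and we write $F=f^m$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

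We use the following standard facts (\cite{BF}, \cite{DK}, \cite{S}, \cite{V}). For $0\le u_0\in C_c^\infty(\Omega)$, problem \eqref{problem} has a unique bounded weak solution. It is continuous in $\overline\Omega\times[0,\infty)$, and it is smooth and positive in $\Omega\times(0,T)$. The comparison principle and the $L^1$-contraction principle hold. Uniformly bounded solutions with equicontinuous initial values are locally equicontinuous in $\Omega\times[0,\infty)$.

\section{Existence of non-radial self-similar solutions}

This section contains the proof of Theorem \ref{existence-thm}. Under the substitution $F=(1-m)^{1/(p-1)}v$, equation \eqref{elliptic} becomes
\begin{equation}\label{v-eqn}
\Delta v+v^p=Bv^{p-1}\Lambda v,\qquad B=-(p-1)\beta.
\end{equation}
We begin with two properties which all profiles have.

\begin{lem}\label{profile-lem}
Let $f$ be a profile in $\R^d$ and $U=\cN f$. There exist constants $c_F,c_U>0$ such that for any $j\ge0$,
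\begin{equation}\label{expansion}
|D^j(F-c_F|y|^{2-d})|+|D^j(U-c_U|y|^{2-d})|\le C_j|y|^{1-d-j}\quad\forall|y|\ge1.
\end{equation}
Moreover
\begin{equation}\label{pohozaev}
\Big(\frac{d-2}{2}-\frac{d}{p+1}\Big)\int_{\R^d}|\nabla v|^2\,dy=B\int_{\R^d}v^{p-1}\Big(y\cdot\nabla v+\frac{d}{p+1}v\Big)^2dy,
\end{equation}
and hence $\beta<0$.
\end{lem}
\begin{proof}
For $r\ge1$ the function $F_r(x)=r^{d-2}F(rx)$ lies between two positive constants on $\{1/2\le|x|\le2\}$ and solves
\[
\Delta F_r+r^{2-(p-1)(d-2)}F_r^{p-1}(\alpha F_r+\beta p\,x\cdot\nabla F_r)=0.
\]
Interior estimates give $|D^jF|\le C_j\la y\ra^{2-d-j}$. Therefore both $g=f$ and $g=-\Delta F$ satisfy $|D^jg|\le C_j\la y\ra^{-d-2-j}$. Splitting the integral which defines $\cN g(y)$ at radius $|y|/2$, we get $\cN g=c|y|^{2-d}+O(|y|^{1-d})$, where $c$ is a positive multiple of $\int g$. Interior estimates give the bounds on the derivatives. Since $F=\cN(-\Delta F)$, we obtain \eqref{expansion}, and $c_F>0$ by \eqref{fast}.

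Let $Z=y\cdot\nabla v+\frac{d}{p+1}v$. Then $\int v^pZ=0$, and $\Lambda v-Z$ is a multiple of $v$. Multiplying \eqref{v-eqn} by $Z$ and integrating by parts we get \eqref{pohozaev}. Its left hand side is positive, so $B>0$.
\end{proof}

For the rest of this section $d=n$, $p_0=\frac{n+2}{n-2}$, $p=p_0+\eps$ and $2\le k\le K$. Recall that $-\Delta W=W^{p_0}$. Let
\[
Z_0=x\cdot\nabla W+\tfrac{n-2}{2}W,\qquad Z_i=\partial_iW\quad(1\le i\le n).
\]
By \cite{BE}, every solution of $\Delta\phi+p_0W^{p_0-1}\phi=0$ in $\dot H^1(\R^n)$ is a linear combination of $Z_0,\dots,Z_n$. Under stereographic projection $W^{p_0+1}dx$ is a multiple of the volume of $S^n$, and the functions $\frac{2}{n-2}Z_i/W$ are the coordinates of $S^n$ up to sign. With $\omega=|S^{n-1}|$ we thus have
\begin{equation}\label{IJ}
I:=\int_{\R^n}W^{p_0+1}=2n\omega c_n^2A,\qquad J:=\int_{\R^n}W^{p_0-1}Z_i^2=\frac{(n-2)^2}{4(n+1)}I\quad(0\le i\le n).
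\end{equation}

Let $\xi_j=Re_{k,j}$, with $j$ taken modulo $k$. The radius $R$ ranges over the interval defined by
\begin{equation}\label{range}
\tfrac12A\eps\le\eta\le2A\eps,\qquad \eta:=\sum_{j\ne0}|\xi_j-\xi_0|^{2-n}=S_kR^{2-n}.
\end{equation}
All constants $C$ and all limits as $\eps\to0$ in this section are uniform in $k\le K$ and in such $R$. Let
\[
\ell=|\xi_1-\xi_0|,\quad r_j=\la x-\xi_j\ra,\quad\rho=\min_jr_j,\quad W_j=W(x-\xi_j),\quad V=\sum_jW_j,\quad Q=\sum_jr_j^{-n-1/4}.
\]

For $|j|\le k/2$ we have $|\xi_j-\xi_0|\ge2|j|\ell/\pi$. Hence $\ell^{2-n}\le\eta\le C\ell^{2-n}$. So $\ell^{2-n}$ is comparable to $\eps$, and $R\ge\ell/2\to\infty$. If $\xi_0$ is a vertex nearest to $x$, then $|x-\xi_j|\ge|j|\ell/\pi$. For such $x$ and any fixed $\nu\ge\frac{3(n-2)}{8}$ it follows that
\begin{equation}\label{sum}
\sum_{j\ne0}r_j^{-\nu}\le C\ell^{-\nu}.
\end{equation}
Here we used that $\nu>1$ if $n\ge5$, and that $k$ is bounded if $n=3,4$. In particular $V\le C$, $Q\le C$, and $V(\xi_0+\cdot)\to W$ in $C^1_{loc}(\R^n)$. By H\"older's inequality and \eqref{sum},
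\begin{equation}\label{key}
V^p\le CV^{p_0}\le C\Big(\sum_jr_j^{-n-1/2}\Big)\Big(\sum_jr_j^{-3(n-2)/8}\Big)^{p_0-1}\le C\rho^{-1/4}Q\quad\mbox{in }\R^n.
\end{equation}

We call a function \emph{symmetric} if it is even in $x_2,\dots,x_n$ and invariant under the rotation by $2\pi/k$ in the $(x_1,x_2)$-plane. Let $X$ and $Y$ be the Banach spaces of symmetric $C^1$ functions and symmetric continuous functions, respectively, with the norms
\[
\|\phi\|_X=\sup\frac{|\phi|+\rho|\nabla\phi|}{V},\qquad\|g\|_Y=\sup\frac{|g|}{Q}.
\]
The convolutions of $\la x\ra^{-n-1/4}$ with $|x|^{2-n}$ and $|x|^{1-n}$ are bounded by $C\la x\ra^{2-n}$ and $C\la x\ra^{1-n}$. Also $|x|\le R+\rho$. Hence
\begin{equation}\label{mapping}
\|V\|_X\le C,\qquad\|\cN g\|_X\le C\|g\|_Y,\qquad R^{-1}|\Lambda\phi|\le C\|\phi\|_XV.
\end{equation}

Let $Y_0(x)=\sum_j\chi(|x-\xi_j|)Z_0(x-\xi_j)$. We first look for $v=V+\phi$ and $b=(b_0,b_1)\in\R^2$ such that
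\begin{equation}\label{modified}
\Delta v+v^p=b_0Y_0+b_1R^{-1}v^{p-1}\Lambda v,\qquad\phi(\xi_0)=\partial_1\phi(\xi_0)=0.
\end{equation}
The multiplier $b_1$ does not have to vanish, since it will become the exponent. For $\|\phi\|_X+|b|\le1/2$ define $\cF(\phi,b)\in X\times\R^2$ by
\[
\cF(\phi,b)=\Big(\phi-\cN\Big[v^p-\sum_jW_j^{p_0}-b_0Y_0-b_1R^{-1}v^{p-1}\Lambda v\Big],\ \phi(\xi_0),\ \partial_1\phi(\xi_0)\Big).
\]
A zero of $\cF$ gives a smooth solution of \eqref{modified} with $V/2\le v\le3V/2$.

\begin{lem}\label{linear-lem}
For small $\eps$ the operator $\cL=D\cF(0,0)$ is invertible on $X\times\R^2$, and $\|\cL^{-1}\|\le C$.
\end{lem}
\begin{proof}
We have $\cL(\phi,b)=(\phi-\cN g,\phi(\xi_0),\partial_1\phi(\xi_0))$, where
\[
g=pV^{p-1}\phi-b_0Y_0-b_1R^{-1}V^{p-1}\Lambda V.
\]
By \eqref{key} and \eqref{mapping},
\begin{equation}\label{g-bd}
|g|/Q\le C\rho^{-1/4}|\phi|/V+C|b|.
\end{equation}
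By \eqref{g-bd} and the Ascoli theorem, $(\phi,b)\mapsto g$ is compact from $X\times\R^2$ to $Y$. So $\cL$ is a compact perturbation of the identity, and it suffices to prove that $\|\phi\|_X+|b|\le C\|\cL(\phi,b)\|$.

Suppose not. Then along some sequence of parameters with $\eps\to0$ there are $(\phi,b)$ with $\|\phi\|_X+|b|=1$ and $\|\cL(\phi,b)\|\to0$. The functions $(\cN g)(\xi_0+\cdot)$ are bounded in $C^{1,1/2}_{loc}$. Hence along a subsequence $b\to\bar b$ and $\phi(\xi_0+\cdot)\to\bar\phi$ in $C^1_{loc}$. The limit is even in $x_2,\dots,x_n$ and satisfies $|\bar\phi|+\la x\ra|\nabla\bar\phi|\le W$ and $\bar\phi(0)=\partial_1\bar\phi(0)=0$. Since $R^{-1}(\Lambda V)(\xi_0+\cdot)\to Z_1$ locally uniformly,
\[
\Delta\bar\phi+p_0W^{p_0-1}\bar\phi=\bar b_0\chi(|x|)Z_0+\bar b_1W^{p_0-1}Z_1.
\]
Multiplying by $Z_0$ and by $Z_1$ and integrating, we get $\bar b=0$. Then $\bar\phi$ is a linear combination of $Z_0$ and $Z_1$, and the two conditions at the origin give $\bar\phi=0$.

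By symmetry $\phi/V\to0$ uniformly on $\{\rho\le L\}$ for every $L$. Now \eqref{g-bd} gives $\|g\|_Y\to0$. Hence $\|\phi\|_X+|b|\to0$, which is a contradiction.
\end{proof}

\begin{lem}\label{nonlinear-lem}
There exists $\delta_0>0$ such that for small $\eps$ the map $\cF$ has a unique zero with $\|\phi\|_X+|b|\le\delta_0$. This zero satisfies $\|\phi\|_X+|b|\to0$ as $\eps\to0$. For fixed $\eps$ and $k$, the vector $b$ is a continuous function of $R$.
\end{lem}
\begin{proof}
The function $|V^p-\sum_jW_j^{p_0}|/Q$ is at most $C\rho^{-1/4}$, and it tends to $0$ uniformly on $\{\rho\le L\}$ for every $L$. Hence $\|\cF(0,0)\|\to0$. Write
\[
v^p=V^p\Big(1+\frac\phi V\Big)^p,\qquad R^{-1}v^{p-1}\Lambda v=V^p\Big(1+\frac\phi V\Big)^{p-1}\frac{\Lambda(V+\phi)}{RV}.
\]
By \eqref{key} and \eqref{mapping}, $D\cF$ is Lipschitz continuous with a uniform constant. So by Lemma \ref{linear-lem}, $\mathrm{Id}-\cL^{-1}\cF$ is a contraction with constant $1/2$ of a closed ball of fixed radius $\delta_0$. Its fixed point has norm at most $C\|\cF(0,0)\|$.

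Now fix $\eps$ and $k$, and let $R_i\to R$. By elliptic estimates any subsequence of the corresponding zeros has a further subsequence which converges in $C^1_{loc}\times\R^2$. By dominated convergence the limit is a zero of $\cF$ for the radius $R$, of norm at most $\delta_0$. Uniqueness gives the continuity.
\end{proof}

The next lemma determines $b_0$ up to an error $o(\eps)$. It uses no rate of convergence for $\phi$.

\begin{lem}\label{multiplier-lem}
There is a constant $c>0$ depending only on $n$ and $\chi$ such that $b_0=c(A\eps-\eta)+o(\eps)$.
\end{lem}
\begin{proof}
Let $D$ be the ball with centre $\xi_0$ and radius $r=\ell/4$. By \eqref{sum} and \eqref{mapping},
\[
v+r_0|\nabla v|+R^{-1}|\Lambda v|\le CW_0\quad\mbox{in }D.
\]
Let $\zeta_0=(x-\xi_0)\cdot\nabla v+\frac{n-2}{2}v$ and $\zeta_1=\partial_1v$. Since $v(\xi_0+\cdot)\to W$ in $C^1_{loc}$, equation \eqref{modified} and dominated convergence give
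\begin{equation}\label{test}
\int_D(\Delta v+v^p)\zeta_0=b_0\int_{\R^n}\chi(|x|)Z_0^2+o(|b|),\qquad\int_D(\Delta v+v^p)\zeta_1=Jb_1+o(|b|).
\end{equation}
The second integrand is a divergence. On $\partial D$ we have $v\le C\ell^{2-n}$ and $|\nabla v|\le C\ell^{1-n}$. So the second integral is $O(\ell^{1-n})=o(\eps)$. The first integral equals
\begin{equation}\label{local}
\Big(\frac{n-2}{2}-\frac{n}{p+1}\Big)\int_Dv^{p+1}+\int_{\partial D}\Big(\zeta_0\,\partial_\nu v-\frac r2|\nabla v|^2\Big)+\frac{r}{p+1}\int_{\partial D}v^{p+1},
\end{equation}
where $\partial_\nu$ is the outer normal derivative. The last term is $O(\ell^{-n})=o(\eps)$. Since
\begin{equation}\label{defect}
\frac{n-2}{2}-\frac{n}{p+1}=\frac{(n-2)^2}{4n}\eps+O(\eps^2),
\end{equation}
the first term is $\frac{(n-2)^2}{4n}I\eps+o(\eps)$.

To compute the middle term let $\Phi=c_n\sum_j|x-\xi_j|^{2-n}$. Since $\|\phi\|_X\to0$, we have $|v-\Phi|+\ell|\nabla(v-\Phi)|=o(\ell^{2-n})$ on $\partial D$. Replacing $v$ by $\Phi$ therefore changes the middle term by $o(\eps)$. The function $\Phi$ is harmonic in $D\setminus\{\xi_0\}$, so the resulting boundary integral does not change when the radius is decreased. The regular part of $\Phi$ has the value $c_n\eta$ at $\xi_0$. Letting the radius tend to zero and using \eqref{IJ}, we find that the integral equals
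\[
-\frac{(n-2)^2}{2}\omega c_n^2\eta=-\frac{(n-2)^2I}{4nA}\eta.
\]
Thus \eqref{local} equals $\frac{(n-2)^2I}{4nA}(A\eps-\eta)+o(\eps)$. Now \eqref{test} gives first $|b|=O(\eps)$ and then the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence-thm}]
By Lemma \ref{multiplier-lem}, for small $\eps$ the number $b_0$ has opposite signs at the two ends of the interval \eqref{range}. Hence $b_0=0$ for some $R=R_k$, and for this radius $\eta=(1+o(1))A\eps$. Then $v$ solves \eqref{v-eqn} with $B=b_1/R_k$. Since $v=(1+o(1))V$, it defines a profile $f_k$. This proves \eqref{shape} and the first formula in \eqref{exponents}.

By \eqref{key}, $\int_{\{\rho\ge L\}}V^{p+1}\le CkL^{-1/4}$ for any $L\ge1$. Together with \eqref{mapping} and the convergence of $v$ near each vertex, this gives
\[
\frac1k\int_{\R^n}v^{p+1}\to I,\qquad\frac{1}{kR_k^2}\int_{\R^n}v^{p-1}\Big(x\cdot\nabla v+\frac{n}{p+1}v\Big)^2\to J.
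\]
Multiplying \eqref{modified} by $v$ and using $b_1\to0$, we also get $k^{-1}\int|\nabla v|^2\to I$. By \eqref{pohozaev}, \eqref{IJ} and \eqref{defect},
\[
B=(1+o(1))\frac{n+1}{n}\,\frac{\eps}{R_k^2}.
\]
Since $\beta_k=-B/(p-1)$, the second formula in \eqref{exponents} follows.

We next compare $\beta_k$ with $\beta_*(n)$. Take the single bubble $V=W$, restrict $X$ and $Y$ to radial functions, and consider the map
\[
(\phi,B)\mapsto\big(\phi-\cN[v^p-W^{p_0}-Bv^{p-1}\Lambda v],\ \phi(0)\big).
\]
The proofs of Lemma \ref{linear-lem} and Lemma \ref{nonlinear-lem} apply to it. The limit equation now has the right hand side $\bar BW^{p_0-1}Z_0$, and the radial kernel is spanned by $Z_0$. We obtain a radially symmetric profile with $\|v-W\|_X\to0$. Its exponent is $\beta_*(n)$ by the uniqueness theorem of \cite{PZ}. Then \eqref{pohozaev} and \eqref{IJ} give
\[
\beta_*(n)=-(1+o(1))\frac{(n+1)(n-2)}{4n}\eps.
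\]
Since $R_k\to\infty$ uniformly in $k$, we have $\beta_*(n)<\beta_k<0$ for small $\eps$.

Finally, the centre of mass of $f_k$ is the origin, so $f_k$ can only be radially symmetric about the origin. But $v(\xi_0)\to W(0)$, while $v(0,\dots,0,R_k)\to0$ by \eqref{sum}. Hence $f_k$ is not radially symmetric.
\end{proof}

\section{The linearized equation and symmetry of profiles}

In this section we study the operator \eqref{A-defn} and prove Theorem \ref{symmetry-thm}. Let $f$ be a profile in $\R^d$. Then $a=pF^{p-1}\le C\la y\ra^{-4}$, and the equation $\psi_s=\cA\psi$ reads
\begin{equation}\label{linearized}
a\psi_s=\Delta\psi+\beta a\,y\cdot\nabla\psi+aq\psi,\qquad q=\alpha+\beta(p-1)\frac{y\cdot\nabla F}{F}.
\end{equation}
The function $q$ is bounded by Lemma \ref{profile-lem}.

Let $\cH=L^2(\R^d,a\,dy)$, and note that $F\in\cH$. By the Hardy inequality and the Rellich theorem, $\dot H^1(\R^d)$ is compactly embedded in $\cH$. Since $|y|^2a$ is bounded, the form
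\[
\mathfrak b(\psi,\varphi)=\int_{\R^d}\nabla\psi\cdot\nabla\varphi-\int_{\R^d}a(\beta y\cdot\nabla\psi+q\psi)\varphi
\]
is bounded on $\dot H^1(\R^d)$ and satisfies $\mathfrak b(\psi,\psi)\ge\frac12\|\nabla\psi\|_{L^2}^2-C\|\psi\|_{\cH}^2$. We take $-\cA$ to be the operator in $\cH$ associated with this form. Then $\cA$ has compact resolvent and generates an analytic semigroup $e^{s\cA}$ (Chapter 1 of \cite{O}). In particular any right half plane contains only finitely many of its eigenvalues.

Fix $0<\kappa<\min(1,|\beta|/4)$ such that no eigenvalue has real part $-\kappa$. Let $\Pi$ be the spectral projection for the eigenvalues with real part larger than $-\kappa$. It is real and has finite rank. The semigroup extends to a group on $\Pi\cH$, and for some $\delta>0$,
\begin{equation}\label{dichotomy}
\|e^{s\cA}(1-\Pi)\|\le Ce^{-(\kappa+\delta)s},\qquad\|e^{-s\cA}\Pi\|\le Ce^{(\kappa-\delta)s}\quad\forall s\ge0.
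\end{equation}
Since $C_c^\infty(\R^d)$ is dense in $\cH$, we can fix a subspace $\cE\subset C_c^\infty(\R^d)$ such that $\Pi:\cE\to\Pi\cH$ is an isomorphism.

\begin{lem}\label{liouville-lem}
Let $\mathcal I\subset\R$ be a closed interval, which may be unbounded or a single point. Let $\psi\in C(\R^d\times\mathcal I)$ be a $W^{2,1}_{2,loc}$ solution of \eqref{linearized} in the interior with $|\psi|\le Ce^{-\kappa s}F$. Suppose that $\Pi\psi(s_+)=0$ if $\mathcal I$ has a largest element $s_+$, and that $\psi(s_-)\in\cE$ if $\mathcal I$ has a smallest element $s_-$. Then $\psi\equiv0$.
\end{lem}
\begin{proof}
Let $s'<s''$ be in $\mathcal I$ and let $\chi_r=\chi(|y|/r)$. Multiplying \eqref{linearized} by $\psi\chi_r^2$ and integrating, we get
\[
\int_{s'}^{s''}\!\!\int_{\R^d}|\nabla(\psi\chi_r)|^2\le C(s',s'')\Big(\|F\|_{\cH}^2+\int_{\R^d}F^2|\nabla\chi_r|^2\Big).
\]
The last integral is $O(r^{2-d})$. Hence $\psi\in L^2(s',s'';\dot H^1(\R^d))$, and $\psi$ is a variational solution for the form $\mathfrak b$. By the uniqueness of such solutions, $\psi(s'')=e^{(s''-s')\cA}\psi(s')$.

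It follows that $\Pi\psi(s')=e^{-(s''-s')\cA}\Pi\psi(s'')$. We take $s''=s_+$, or we let $s''\to\infty$ and use \eqref{dichotomy}. In both cases $\Pi\psi\equiv0$. If $s_-$ exists, then $\psi(s_-)\in\cE\cap\ker\Pi=\{0\}$, and so $\psi\equiv0$. Otherwise
\[
\|\psi(s'')\|_{\cH}\le Ce^{-(\kappa+\delta)(s''-s')}e^{-\kappa s'}\to0\quad\mbox{as }s'\to-\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{symmetry-thm}]
(i) Let $U=\cN f$ and $P_i=-\partial_iU/y_i$. The functions $P_i$ are smooth and even in each variable. In $\{y_i>0\}$ the function $-\partial_iU$ is superharmonic and not identically zero, and it vanishes on the boundary and at infinity. By the maximum principle and the Hopf lemma, $P_i>0$ in $\R^n$. By \eqref{expansion},
\begin{equation}\label{P-infty}
P_i=(n-2)c_U|y|^{-n}+O(|y|^{-n-1}),\qquad\nabla P_i=O(|y|^{-n-1})\quad\mbox{as }|y|\to\infty.
\end{equation}
To see this where $|y_i|\le|y|/2$, write $P_i$ as the mean of $-\partial_i^2U$ over the segment from $y$ to its projection on $\{y_i=0\}$.

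By \eqref{elliptic}, the functions $F$ and $(\alpha-2\beta)U+\beta y\cdot\nabla U$ have the same Laplacian. Both vanish at infinity, so they are equal. Differentiating this identity, we get
\[
\alpha P_i+\beta y\cdot\nabla P_i=-\partial_iF/y_i\ge0.
\]
Since $\Delta\partial_iU+a\,\partial_iF=0$, it follows that
\begin{equation}\label{P-eqn}
L_iP_i=0,\qquad L_i=\Delta+\frac{2}{y_i}\partial_i+a(\alpha+\beta y\cdot\nabla).
\end{equation}
On $\{y_i=0\}$ the operator $y_i^{-1}\partial_i$, applied to functions which are even in $y_i$, is understood as $\partial_i^2$.

We claim that $h=\partial_1P_2\le0$ in $\{y_1>0\}$. There $\partial_1a\le0$, so differentiating \eqref{P-eqn} gives
\begin{equation}\label{h-ineq}
L_2h=-\beta ah-(\partial_1a)(\alpha P_2+\beta y\cdot\nabla P_2)\ge-\beta ah.
\end{equation}
The quotient $h/P_2$ vanishes on $\{y_1=0\}$, and it tends to $0$ at infinity by \eqref{P-infty}. If the claim fails, the quotient has a positive maximum in $\{y_1>0\}$. At that point $L_2h\le0$, because $L_2P_2=0$. Since $\beta<0$, this contradicts \eqref{h-ineq}, and the claim follows.

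Let $L=L_2+\frac2{y_1}\partial_1=L_1+\frac{2}{y_2}\partial_2$. By \eqref{P-eqn} and the claim,
\[
LP_1=LP_2=-\frac{2\,\partial_1\partial_2U}{y_1y_2}\le0\quad\mbox{in }\R^n.
\]
Suppose that $\gamma=\inf P_1/P_2<1$. By \eqref{P-infty} the infimum is attained. The function $w=P_1-\gamma P_2\ge0$ has a zero and satisfies $Lw=(1-\gamma)LP_2\le0$. If we regard $y_1$ and $y_2$ as the radial variables of two copies of $\R^3$, then $L$ becomes an elliptic operator with smooth coefficients in $\R^{n+4}$. The strong maximum principle gives $w\equiv0$, which contradicts \eqref{P-infty}.

Hence $P_1\ge P_2$. The same argument applies to any pair of indices, so all the $P_i$ are equal. Thus $\nabla U$ is parallel to $y$, and $U$ and $f$ are radially symmetric.

(ii) The elements of $\cH$ which are odd in $y_i$ form an invariant subspace for $e^{s\cA}$. On this subspace $e^{s\cA}$ is the semigroup of the Dirichlet problem for \eqref{linearized} in $\{y_i>0\}$, which is compact, positive and irreducible (Chapter 4 of \cite{O}). Differentiating \eqref{elliptic} we find $\cA\partial_iF=-\beta\partial_iF$. By the Krein--Rutman theorem, the spectral bound $\mu_i\ge-\beta$ on the subspace is a simple eigenvalue, with an eigenfunction which is positive in $\{y_i>0\}$.

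If $\mu_i=-\beta$, then $\partial_iF$ has one sign in $\{y_i>0\}$. The sign is negative because $F$ vanishes at infinity. If this happens for all $i$, then $f$ is radially symmetric by (i). Hence $\mu_i>-\beta$ for some $i$.
\end{proof}

\section{Approximate solutions and barriers}

In this section and the next we assume the hypotheses of Theorem \ref{realization-thm}. We keep $\kappa$, $\Pi$ and $\cE$ from section three. The notation for the polygon in section two is no longer used. Our aim here is to show that a solution which stays close to the profile in its core stays close to it in all of $\Omega$.

Let $s=-\log(T-t)$ and $v=(T-t)^{-m/(1-m)}u^m$. Then \eqref{fde} becomes
\begin{equation}\label{rescaled}
\cS[v]:=(v^p)_s-\Delta v-\frac{v^p}{1-m}=0,\qquad s>s_0:=-\log T.
\end{equation}
We will take $s_0$ large. Let
\[
\lambda=e^{\beta s},\qquad y=\pi(x)/\lambda,\qquad\mu=\lambda^{d-2-\theta}.
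\]
By Lemma \ref{profile-lem}, $\lambda\to0$ as $s\to\infty$. In case (II) all functions will be invariant under rotations of $x'$, and
\begin{equation}\label{laplacian}
\Delta_x\big(g(\pi(x))\big)=(\Delta g)(\pi(x))+\frac{n-d}{|x'|}(\partial_1g)(\pi(x)).
\end{equation}
In case (I) the last term is absent.

\begin{lem}\label{green-lem}
As $\varrho\to0$ we have $|G-\varrho^{2-d}|+\varrho|\nabla(G-\varrho^{2-d})|\le C\varrho^{3-d}$.
\end{lem}
\begin{proof}
The Green potential differs from the Newtonian potential by a function which is smooth near $\Sigma$. This settles case (I). In case (II) let $l=n-d$. For $\xi\in\Sigma$ let $\tau$ be the distance from $\xi$ to the point of $\Sigma$ nearest to $x$. Then $|x-\xi|^2=\varrho^2+|x'|\tau^2/r_0$. For $\tau\le r_0$ the distribution of $\tau$ on $\Sigma$ has density $c\tau^{l-1}(1+O(\tau^2))$. Hence, up to a constant factor, the potential is
\[
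\int_0^\infty\Big(\varrho^2+\frac{|x'|}{r_0}\tau^2\Big)^{\frac{2-n}{2}}\tau^{l-1}d\tau+O\Big(1+\int_0^{r_0}(\varrho+\tau)^{3-d}d\tau\Big)=c'\varrho^{2-d}+O(\varrho^{3-d}).
\]
By \eqref{laplacian}, $\Delta(G-\varrho^{2-d})=O(\varrho^{1-d})$. The gradient bound follows from interior estimates on balls of radius $\varrho/2$.
\end{proof}

Let $\zeta=\la x\ra^{2-n}$ if $\Omega=\R^n$. If $\Omega$ is bounded, let $\zeta$ solve $-\Delta\zeta=1$ in $\Omega$ with $\zeta=0$ on $\partial\Omega$. In both cases $-\Delta\zeta$ is positive and integrable, and $\zeta\le CG$. Outside any neighbourhood of $\Sigma$ we have $G\le C\zeta$ and $G^p\le C|\Delta\zeta|$.

Fix a small $\varrho_0>0$ and let $\chi_1=\chi(\varrho/\sqrt\lambda)$. We define an approximate solution $V$, a barrier $H$ and a weight $M$ by
\begin{align*}
V&=\chi_1\lambda^{-\theta}F(y)+(1-\chi_1)c_F\mu G,\\
H&=\mu\big(G+\zeta-\lambda^{1/2}\chi(\varrho/\varrho_0)\varrho^{3/2-d}\big),\\
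M&=\lambda^{-\theta-2}\la y\ra^{-d-1/2}\mathbf 1_{\{\varrho<\varrho_0\}}+\mu|\Delta\zeta|.
\end{align*}

\begin{lem}\label{approx-lem}
There are positive constants $c$, $C$, $L_0$ such that for all large $s$,
\begin{gather}
V=(1+O(\lambda^{1/2}))\lambda^{-\theta}F(y)\varrho^{d-2}G,\qquad|V_s|\le CV\quad\mbox{in }\Omega,\label{V-shape}\\
V^p\le C(\la y\ra^{-1}+\lambda)M,\qquad|\cS[V]|\le C\lambda^{1/4}M\quad\mbox{in }\Omega,\label{V-error}\\
cV\le H\le CV,\qquad|H_s|\le CV,\qquad-\Delta H\ge cM\quad\mbox{in }\{|y|\ge L_0\}.\label{H-bd}
\end{gather}
\end{lem}
\begin{proof}
For $\varrho\le2\sqrt\lambda$, Lemma \ref{green-lem} gives $\varrho^{d-2}G=1+O(\lambda^{1/2})$. For $\varrho\ge\sqrt\lambda$, \eqref{expansion} gives $\lambda^{-\theta}F(y)\varrho^{d-2}=c_F\mu(1+O(\lambda^{1/2}))$. These two estimates and $|\Lambda F|\le CF$ imply \eqref{V-shape}.

Note that $\theta p=\theta+2$ and $\mu^{p-1}\le\lambda^2$. Hence $V^p\le C\lambda^{-\theta-2}\la y\ra^{-d-2}$ for $\varrho<\varrho_0$, and $V^p\le C\lambda^2\mu|\Delta\zeta|$ for $\varrho\ge\varrho_0$. This is the first inequality in \eqref{V-error}.

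For $\varrho\le\sqrt\lambda$ all terms of $\cS[V]$ cancel by \eqref{elliptic}, except the one which comes from the last term of \eqref{laplacian}. So there
\[
|\cS[V]|\le C\lambda^{-\theta-1}\la y\ra^{1-d}\le C\lambda^{1/4}M.
\]
For $\varrho\ge\sqrt\lambda$ we have $|\cS[V]|\le CV^p+|\Delta V|$ and $V^p\le C\lambda^{1/2}M$. If $\varrho\ge2\sqrt\lambda$, then $\Delta V=0$. If $\sqrt\lambda\le\varrho\le2\sqrt\lambda$, then $\Delta V=\Delta(\chi_1g)$ with $g=\lambda^{-\theta}F(y)-c_F\mu G$. By \eqref{expansion}, \eqref{laplacian} and Lemma \ref{green-lem}, in this region
\[
\varrho^{-2}|g|+\varrho^{-1}|\nabla g|+|\Delta g|\le C\lambda^{1/2}\lambda^{-\theta-2}|y|^{-d}\le C\lambda^{1/4}M.
\]
This proves \eqref{V-error}.

For $|y|\ge1$ the function $V$ is comparable to $\mu G$. Since $\lambda^{1/2}\varrho^{3/2-d}=|y|^{-1/2}\varrho^{2-d}$, the bounds on $H$ and $H_s$ hold when $L_0$ is large. By \eqref{laplacian},
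\[
\mu\lambda^{1/2}\Delta\varrho^{3/2-d}=\tfrac12\big(d-\tfrac32\big)(1+O(\varrho))\lambda^{-\theta-2}|y|^{-d-1/2}.
\]
As $\varrho_0$ is small, this gives $-\Delta H\ge cM$ for $\varrho<\varrho_0$. In $\{\varrho_0\le\varrho\le2\varrho_0\}$ the last term of $H$ contributes $O(\mu\lambda^{1/2})$ to $\Delta H$, which is absorbed by $\mu|\Delta\zeta|$. For $\varrho\ge2\varrho_0$ we have $-\Delta H=M$.
\end{proof}

We now choose the constants. Let $V^\pm=V\pm C_1e^{-\kappa s}H$ with $C_1\ge1$. At points where $|y|\ge L_0$ and $C_1e^{-\kappa s}H\le V/2$, Lemma \ref{approx-lem} gives
\[
\pm\cS[V^\pm]\ge C_1e^{-\kappa s}(cM-CV^p)-C\lambda^{1/4}M,
\]
with $c$ and $C$ independent of $C_1$. By \eqref{V-error} we can fix $L\ge L_0$ such that $CV^p\le cM/2$ for $|y|\ge L$ and large $s$. We also take $L$ so large that all elements of $\cE$ are supported in $\{|y|<L\}$. We then fix $C_1$ such that
\begin{equation}\label{C1}
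C_1H\ge2\lambda^{-\theta}\quad\mbox{on }\{|y|=L\}.
\end{equation}
Since $\kappa<|\beta|/4$, for all large $s_0$ we obtain
\begin{equation}\label{barriers}
V/2\le V^\pm\le2V,\qquad\pm\cS[V^\pm]\ge\tfrac c4e^{-\kappa s}M\quad\mbox{in }\{|y|\ge L,\ s\ge s_0\}.
\end{equation}

The function $V^-$ is positive, so it has to be lowered before it can be compared with a compactly supported initial value. Fix $0<\sigma<1$ with $(p-\sigma)(n-2)\ge n+2$, and let
\[
h(s)=h_0(s_0+1-s)_+^{1/\sigma},\qquad\underline V=(V^--h)_+.
\]
Where $\underline V>0$ we have $h\le V$. Hence $h+|h'|\le Ch_0^\sigma V^{1-\sigma}$ there, and
\[
\cS[\underline V]\le\cS[V^-]+C(h+|h'|)V^{p-1}\le\cS[V^-]+Ch_0^\sigma V^{p-\sigma}\mathbf 1_{\{s\le s_0+1\}}.
\]
By the choice of $\sigma$, the quotient $V^{p-\sigma}/M$ is bounded on $\Omega\times[s_0,s_0+1]$. So we can choose $h_0>0$, depending on $s_0$, such that for all $s\ge s_0$,
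\begin{equation}\label{lower}
\cS[\underline V]\le0\ \mbox{ in }\{|y|\ge L,\ \underline V>0\},\qquad h\le e^{-\kappa s}V\ \mbox{ in }\{\varrho\le\varrho_0\}.
\end{equation}

Choose $\chi_0\in C_c^\infty(\Omega)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $\{V(\cdot,s_0)\ge h_0\}$. For $\xi\in\cE$ with $\|\xi\|_\infty\le2$, let $u$ be the solution of \eqref{problem} with
\begin{equation}\label{data}
u_0=T^{\frac1{1-m}}\chi_0\,\big(V+e^{-\kappa s}\lambda^{-\theta}\xi(y)\big)^p\Big|_{s=s_0},\qquad T=e^{-s_0}.
\end{equation}
For large $s_0$ the expression in the bracket is positive, so $0\le u_0\in C_c^\infty(\Omega)$. At this stage $T$ need not be the extinction time of $u$. Let $v$ be the corresponding solution of \eqref{rescaled}, and define
\[
\phi(y,s)=\begin{cases}\lambda^\theta v-F(y)&\mbox{if }|y|<\lambda^{-1/2}\\0&\mbox{otherwise,}\end{cases}
\qquad N(\xi,s_1)=\max_{|y|\le L,\ s_0\le s\le s_1}e^{\kappa s}|\phi(y,s)|.
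\]
Then $\phi(\cdot,s_0)=e^{-\kappa s_0}\xi$ and $N(\xi,s_0)=\|\xi\|_\infty$.

\begin{lem}\label{outer-lem}
Let $s_0$ be large and $N(\xi,s_1)\le1$. Then for $s_0\le s\le s_1$,
\begin{equation}\label{outer}
|v-V|\le Ce^{-\kappa s}V+h\quad\mbox{in }\Omega,\qquad|\phi|\le Ce^{-\kappa s}F\quad\mbox{in }\R^d,
\end{equation}
where $C$ is independent of $s_0$, $s_1$ and $\xi$.
\end{lem}
\begin{proof}
The second inequality follows from the first one and \eqref{lower}. The first one holds in $\{|y|\le L\}$ by assumption. In particular $v$ has not vanished at time $s_1$, so it is smooth and positive for $s_0<s\le s_1$. It remains to prove that $\underline V\le v\le V^+$ in $\{|y|\ge L\}$. These inequalities hold at $s=s_0$ by \eqref{data}, and they hold strictly on $\{|y|=L\}$ by \eqref{C1}.

Let $(w_1,w_2)$ be $(\underline V,v)$ or $(v,V^+)$. Put $z=(w_1-w_2)_+$ and $Z=(w_1^p-w_2^p)_+$ in $\{|y|\ge L\}$, and extend both functions by zero. By \eqref{barriers}, \eqref{lower} and Kato's inequality,
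\[
Z_s\le\Delta z+\frac{Z}{1-m}\quad\mbox{in }\mathcal D'(\Omega\times(s_0,s_1)).
\]
Since $\zeta$ is superharmonic, the comparison principle gives $u^m\le C'\zeta$. Hence $z\le C'\zeta$, with a larger constant $C'$ which may depend on $s_0$ and $s_1$.

Let $\Theta$ be a smooth convex function with $\Theta=0$ on $[0,1]$ and $\Theta'=1$ on $[2,\infty)$, and let $\zeta_j=\Theta(j\zeta)/j\in C_c^\infty(\Omega)$. Then $\Delta\zeta_j\ge-|\Delta\zeta|$ and $\int\Delta\zeta_j=0$. So $(\Delta\zeta_j)_+$ has integral at most $\int|\Delta\zeta|$, and it is supported in $\{\zeta\le2/j\}$. Therefore
\[
\frac{d}{ds}\int_\Omega Z\zeta_j\,dx\le\frac{1}{1-m}\int_\Omega Z\zeta_j\,dx+\frac{2C'}{j}\int_\Omega|\Delta\zeta|\,dx.
\]
Since $Z=0$ at $s=s_0$, Gronwall's inequality and the limit $j\to\infty$ give $Z\equiv0$.
\end{proof}

\section{Extinction behaviour of solutions}

We now choose $\xi$ so that $N(\xi,s)\le1$ for all $s$. By $L^1$-contraction and local equicontinuity, $v$ is a continuous function of $(\xi,x,s)$. Hence $N(\xi,s)$ and
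\[
\Psi(\xi,s)=\Pi\phi(\cdot,s)\in\Pi\cH
\]
are continuous for $\|\xi\|_\infty\le2$ and $s\ge s_0$.

\begin{lem}\label{exit-lem}
If $s_0$ is sufficiently large, there is no pair $(\xi,s_1)$ with $N(\xi,s_1)=1$ and $\Psi(\xi,s_1)=0$.
\end{lem}
\begin{proof}
Suppose that such pairs $(\xi^j,s_1^j)$ exist for a sequence $s_0^j\to\infty$, and let $\phi^j$ be the corresponding functions. Let $\bar s^j\in[s_0^j,s_1^j]$ be a time at which the maximum in the definition of $N$ is attained. Define
\[
\psi^j(y,s)=e^{\kappa\bar s^j}\phi^j(y,\bar s^j+s),\qquad s\in\mathcal I_j=[s_0^j-\bar s^j,\ s_1^j-\bar s^j].
\]
By Lemma \ref{outer-lem},
\begin{equation}\label{psi-bd}
|\psi^j|\le Ce^{-\kappa s}F\quad\mbox{in }\R^d\times\mathcal I_j,\qquad\max_{|y|\le L}|\psi^j(y,0)|=1.
\end{equation}
Along a subsequence the endpoints of $\mathcal I_j$ converge in $[-\infty,\infty]$ to those of a closed interval $\mathcal I$ which contains $0$.

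In $\{|y|<\lambda^{-1/2}\}$ the function $w=F+\phi^j$ satisfies
\[
pw^{p-1}w_s=\Delta w+\alpha w^p+\beta pw^{p-1}y\cdot\nabla w+\frac{(n-d)\lambda}{r_0+\lambda y_1}\partial_1w,
\]
where the last term is absent in case (I). Subtract the equation \eqref{elliptic} for $F$ and multiply by $e^{\kappa\bar s^j}$. We get a linear parabolic equation for $\psi^j$. Since $w/F\to1$ uniformly, its coefficients converge locally uniformly to those of \eqref{linearized}. On bounded sets its inhomogeneous term is $O(e^{(\kappa+\beta)\bar s^j})$, which tends to zero.

If $\mathcal I$ has a smallest element $s_-$, the initial values $e^{\kappa(\bar s^j-s_0^j)}\xi^j$ are bounded in the finite dimensional space $\cE\subset C_c^\infty(\R^d)$. We apply the interior parabolic $L^r$ estimates with $r$ large, and in this case also the estimates up to the initial time. They show that $\psi^j$ is bounded in $W^{2,1}_r$ and uniformly H\"older continuous on bounded subsets of $\R^d\times\mathcal I_j$.

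Extend $\psi^j$ as a constant in $s$ beyond each end of $\mathcal I_j$. Then a subsequence converges locally uniformly to a continuous function $\psi$ which solves \eqref{linearized} in the interior of $\R^d\times\mathcal I$ and satisfies \eqref{psi-bd}. If $s_-$ exists, then $\psi(s_-)\in\cE$. If $\mathcal I$ has a largest element $s_+$, then by dominated convergence the final values of $\psi^j$ converge to $\psi(s_+)$ in $\cH$, and so $\Pi\psi(s_+)=0$. By Lemma \ref{liouville-lem}, $\psi\equiv0$. This contradicts $\max_{|y|\le L}|\psi(y,0)|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realization-thm}]
Fix $s_0$ as in Lemma \ref{exit-lem}, and let $\mathcal U_s=\{\xi\in\cE:\|\xi\|_\infty<2,\ N(\xi,s)<1\}$. For any $s_1>s_0$ the set
\[
\{(\xi,s):s_0\le s\le s_1,\ \xi\in\mathcal U_s\}
\]
is bounded and relatively open in $\cE\times[s_0,s_1]$. Since $N(\xi,s)\ge\|\xi\|_\infty$, we have $N=1$ on its relative boundary. By Lemma \ref{exit-lem}, $\Psi\ne0$ there. The homotopy invariance of the Brouwer degree on varying domains gives
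\[
\deg(\Psi(\cdot,s_1),\mathcal U_{s_1},0)=\deg(\Psi(\cdot,s_0),\mathcal U_{s_0},0)=\pm1,
\]
because $\mathcal U_{s_0}$ is the unit ball of $\cE$ and $\Psi(\xi,s_0)=e^{-\kappa s_0}\Pi\xi$ is a linear isomorphism.

Hence the compact sets $\{\xi:N(\xi,s_1)\le1\}$ are not empty. They decrease as $s_1$ increases, so they have a common point $\xi$. For this $\xi$, Lemma \ref{outer-lem} gives
\[
|v-V|\le Ce^{-\kappa s}V\quad\mbox{in }\Omega\times[s_0+1,\infty).
\]
Since $(T-t)^{m/(1-m)}\lambda^{-\theta}=(T-t)^{m\alpha}$ and $\lambda^{1/2}\le e^{-\kappa s}$, this estimate and \eqref{V-shape} give \eqref{relative}.

The function $\varrho^{d-2}G$ is bounded and tends to $1$ at $\Sigma$. Hence $(T-t)^{-\alpha}\|u(\cdot,t)\|_{L^\infty}\to\max f$. Let $1\le q<\infty$. By dominated convergence, the integral of $(T-t)^{-q\alpha}\lambda^{-d}u^q$ over $\{\varrho<\varrho_0\}$ tends to $|\Sigma|\int_{\R^d}f^q$, where $|\Sigma|=1$ in case (I). The integral over the rest of $\Omega$ is $O(\lambda^{qp(d-2)-d})$, which tends to zero. This proves \eqref{norms}.

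Finally, $\alpha-d\beta=\frac1{1-m}+|\beta|\big(d-\frac{2}{1-m}\big)>0$. So the mass of $u$ tends to zero as $t\nearrow T$, and $T$ is the extinction time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rates-cor}]
Apply Theorem \ref{realization-thm} in case (I) to the profiles $f_k$. For $n\ge5$ and fixed $m$ we have $\beta_*(n)<\beta_k<0$. Since $S_k\to\infty$, \eqref{exponents} gives $\beta_k\to0$ as $k\to\infty$.

For $n=3,4$ write $S_k$ as the sum of $(2\sin(\pi|j|/k))^{2-n}$ over $-k/2<j\le k/2$, $j\ne0$. This shows that $S_k$ is strictly increasing in $k$. Hence by \eqref{exponents}, for any $K$ the exponents $\beta_2,\dots,\beta_K$ are distinct when $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere-cor}]
The condition on $d$ is equivalent to $d\ge3$ and $m<\frac{d-2}{d+2}$, and it holds at least for $d=n-1$ and $d=n$. Apply Theorem \ref{realization-thm} to the radially symmetric profile in $\R^d$ given by \cite{PZ}, and use \eqref{norms} with $q=\infty$ and $q=1$. If $d\ne d'$ and $\alpha_*(d)=\alpha_*(d')$, then $\beta_*(d)=\beta_*(d')$. This number is negative by Lemma \ref{profile-lem}, so the two exponents of the mass are different.
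\end{proof}

\end{document}
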